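\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\p}{\partial}
\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathcal C}
\newcommand{\N}{\mathcal N}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fB}{\mathfrak B}
\newcommand{\vr}{\varrho}

\begin{document}

\title[A local energy for Maxwell and Weyl scalars]{A Local Conserved Energy for Axially
Symmetric Maxwell and Weyl Scalars on Kerr Black Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the axially symmetric Teukolsky equations of spin $\pm1$ and $\pm2$ have a local,
conserved and positive-definite energy on every Kerr exterior with $|a|\le M$. For the Maxwell
scalars the energy is an explicit sum of squares. For the Weyl scalars it dominates a global
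weighted $L^2$ norm with a universal constant, and for $a\neq0$ the regularity in this bound is
optimal. Pointwise bounds follow that are uniform up to and including the extremal case.
\end{abstract}

\maketitle

\section{Background and Introduction}

\noindent In Boyer-Lindquist coordinates, the Kerr metric with mass $M>0$ and rotation parameter
$|a|\le M$ is
\begin{equation}
\bar g=-\frac{\Delta}{\Sigma}(dt-a\sin^2\theta\,d\phi)^2
+\frac{\sin^2\theta}{\Sigma}(\vr^2d\phi-a\,dt)^2+\frac{\Sigma}{\Delta}dr^2+\Sigma\,d\theta^2,
\end{equation}
where $\vr^2=r^2+a^2$, $\Delta=\vr^2-2Mr$, $\Sigma=|\zeta|^2$ and $\zeta=r-ia\cos\theta$. We work
in the exterior $r>r_+=M+\sqrt{M^2-a^2}$. Electromagnetic and gravitational radiation on this
background is described by the Maxwell scalars $\Phi_0,\Phi_2$ and the linearized Weyl scalars
$\Psi_0,\Psi_4$. These are gauge-invariant, and each obeys a decoupled equation \cite{T}. Two
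difficulties arise when one looks for an energy in these variables:
\begin{enumerate}
\item The decoupled equations are not self-adjoint, so their natural conserved current pairs two
different fields.
\item For $a\ne0$, the Hamiltonian density of the underlying field is indefinite in the
ergo-region, even in axial symmetry.
\end{enumerate}

In axial symmetry, the second difficulty has been overcome in other variables. For Maxwell fields
this was done by Moncrief and Gudapati \cite{MG} and by Prabhu and Wald \cite{PW1}. For metric
perturbations it was done, with twist potentials and elliptic gauge conditions, by Dain and Gentile
de Austria \cite{DA} for $|a|=M$ and in \cite{MG,G2} for $|a|<M$. A Kerr-Newman Penrose inequality
in axial symmetry, the nonlinear counterpart of this positivity, was recently announced in
\cite{OA}. Our starting point is the work of Gudapati \cite{G}, who obtained positive-definite
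conserved energies for the Maxwell scalars when $|a|<M$. Those energies involve all three scalars
and are nonlocal, because the twist potentials are recovered by convolution with a Green's
function. The Weyl scalars were left for later work.

As for the first difficulty, the Teukolsky-Starobinsky identities lead to a current in a single
field \cite{TP}. Its frequency-space form is central to the work of Shlapentokh-Rothman and
Teixeira da Costa \cite{ST}. Local currents of this kind were constructed by Grant and Flanagan
\cite{GF}, see also \cite{ZGC}, but conservation says nothing about their sign. On Schwarzschild,
Prabhu and Wald \cite{PW2} proved that the canonical energy generated by a Hertz potential is
positive, and they suggested extending the method to Kerr. Collingbourne and Holzegel \cite{CH}
derived bounds for the Weyl scalars on Schwarzschild from conservation laws. For $a\neq0$, the
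energies obtained from Chandrasekhar's transformation \cite{DHR,Ma,ST} are not conserved.

Decay for the Teukolsky equation is known for $|a|<M$ \cite{ST,Mi}, and proofs of nonlinear
stability in this range have appeared \cite{Hi,Sz}. These results do not reach $|a|=M$. There,
axially symmetric scalar waves are understood \cite{Ar}, while the estimates for Maxwell fields in
\cite{BT} are conditional on estimates for the Teukolsky equation.

In this work we resolve both difficulties in axial symmetry, for the closed range $|a|\le M$. We
write down one local conserved energy $E$ for a single decoupled scalar. For Maxwell scalars, $E$
is a sum of squares (Theorem \ref{thm:max}). Our main result, Theorem \ref{thm:weyl}, concerns the
Weyl scalars. For $\Psi_0$ it states that
\[
E\ \ge\ c_0M^2\int_{\{t=\mathrm{const}\}}\Big|\frac{\Delta^2\Psi_0}{\vr^3}\Big|^2dr_*\,
\sin\theta\,d\theta ,
\]
where $r_*$ is the tortoise coordinate and $c_0>0$ is a universal constant. To our knowledge, this
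is the first coercive local conservation law for the Weyl scalars of a rotating black hole.

The Maxwell case is elementary. In the Weyl case we do not obtain a pointwise positive density.
Instead we use Millet's decay theorem \cite{Mi} for $|a|<M$ to express $E$ by fluxes, an idea that
H\"afner and Klein \cite{HK} applied to the symplectic form. The lower bound then comes from a
duality argument in which none of the constants of \cite{Mi} appear. This is why it survives at
$|a|=M$.

Let us fix the notation. Put
\[
dr_*=\frac{\vr^2}{\Delta}dr,\quad d\sigma=\sin\theta\,d\theta,\quad w=\frac{\Delta}{\vr^4},\quad
b=a^2w\sin^2\theta,\quad D=\p_r-\frac{\vr^2}{\Delta}\p_t .
\]
A subscript $*$ denotes $\p_*=\p/\p r_*$. From $\Delta\le(r-|a|)^2$ and $4|a|(r-|a|)\le\vr^2$ we
get $b\le a^2w\le1/16$. In the Kinnersley tetrad, Teukolsky's variables are $\psi_1=\Phi_0$,
$\psi_{-1}=\zeta^2\Phi_2$, $\psi_2=\Psi_0$ and $\psi_{-2}=\zeta^4\Psi_4$. For $s\in\{1,2\}$ we set
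\[
P(t,r,\theta)=\Delta^s\psi_s(t,r,\theta)\qquad\text{or}\qquad
P(t,r,\theta)=\psi_{-s}(-t,r,\theta).
\]
In both cases the axially symmetric Teukolsky equation is $\T P=0$, where
\begin{align}
\T&=\Delta D^2+(1-s)\Delta'D+2\vr^2\p_tD-2(2s-1)r\p_t-\Lambda,\label{T}\\
\Lambda&=\Lambda_0-a^2\sin^2\theta\,\p_t^2+2ias\cos\theta\,\p_t,\qquad
\Lambda_0=-\p_\theta^2-\cot\theta\,\p_\theta+s^2\cot^2\theta+s.\notag
\end{align}
A \emph{field} is $\sin^s\theta$ times a smooth complex function of $(t,r,\cos\theta)$, that is, a
smooth axially symmetric function of spin weight $s$. On fields, $\Lambda_0$ has the eigenvalues
$(\ell+s)(\ell-s+1)\ge2s$, $\ell\ge s$. A \emph{solution} is a field with $\T P=0$ and compactly
supported Cauchy data. Expanding \eqref{T} gives
\begin{align}
w\T={}&\p_*^2-(1-b)\p_t^2-w\Lambda_0+\Big(\frac{(1-s)\Delta'}{\vr^2}
-\Big(\frac{\Delta}{\vr^2}\Big)'\Big)\p_*\notag\\
&+2s\Big(\frac{M(r^2-a^2)}{\vr^4}-w(r+ia\cos\theta)\Big)\p_t .\label{wT}
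\end{align}
Along characteristics we have $|dt|\ge(1-a^2w)|dr_*|$, and $\int w\,dr_*<\infty$. Hence each
solution is supported in a region $|r_*|\le|t|+C$. We write
$\langle f,g\rangle=\int f\bar g\,dt\,dr\,d\sigma$, and $\T^*$ is the formal adjoint for this
product.

\begin{proposition}\label{prop:cons}
For a field $P$, let $\Xi=D^{s-1}P$, $Q=D^sP$ and
\begin{equation}\label{e}
e=\frac12\Big(\frac{\vr^4}{\Delta}(1-b)|Q_t|^2+\Delta|Q_r|^2+|Q_\theta|^2
+\frac{s^2|Q|^2}{\sin^2\theta}\Big)-s^2\frac{\vr^2}{\Delta}|\Xi_t|^2 .
\end{equation}
Then, with $G=\Delta\Re(Q_r\bar Q_t)-s^2|\Xi_t|^2$,
\begin{equation}\label{div}
\p_te-\p_rG-\frac1{\sin\theta}\p_\theta\big(\sin\theta\Re(Q_\theta\bar Q_t)\big)
=-\Re(D^s\T P\cdot\bar Q_t).
\end{equation}
In particular, $E[P]=\int e\,dr\,d\sigma$ is independent of $t$ for every solution. Moreover,
$D^{2s}\T=\T^*D^{2s}$.
\end{proposition}

\begin{proof}
The operator $D$ commutes with $\p_t$ and $\Lambda$, and $Dr=1$. By the Leibniz rule,
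\begin{align*}
D^k\T={}&\big[\Delta D^2+(k+1-s)\Delta'D+k(k+1-2s)+2\vr^2\p_tD\\
&\quad+2(2k+1-2s)r\p_t-\Lambda\big]D^k+2k(k-2s)\p_tD^{k-1}.
\end{align*}
For $k=2s$ the last term vanishes and the bracket is $\T^*$. For $k=s$ we obtain
\begin{align}
D^s\T P={}&\p_r(\Delta Q_r)-\frac{\vr^4}{\Delta}(1-b)Q_{tt}
+\frac{\p_\theta(\sin\theta\,Q_\theta)}{\sin\theta}-\frac{s^2Q}{\sin^2\theta}\notag\\
&-2ias\cos\theta\,Q_t-2s^2\Xi_t.\label{Q}
\end{align}
Multiply by $\bar Q_t$ and take the real part. The term containing $i$ drops out, and
$2\Re(\Xi_t\bar Q_t)=D|\Xi_t|^2$. This proves \eqref{div}.
\end{proof}

Thus $E$ is a positive wave energy for $Q$ minus a single term, and the problem is to absorb that
term. For a compactly supported field $g$, let $u^+$ and $u^-$ be the retarded and advanced fields
with $\T u^\pm=g$, and put $P_g=u^+-u^-$. Every solution $P$ is of this form: take
$g=\T(\chi P)$, where $\chi(t)$ is a smooth step from $0$ to $1$, so that $u^+=\chi P$.
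Integrating \eqref{div} for $u^+$ gives
\begin{equation}\label{work}
E[P_g]=-\Re\langle D^sg,\p_tD^su^+\rangle .
\end{equation}

For $s=1$ the negative term can be absorbed explicitly. The quantity $\varphi$ below is modelled on
the twist potentials of \cite{G,MG,PW1}, applied to the Maxwell field that $P$ generates as a Hertz
potential. For $a=0$ it is Chandrasekhar's transformation \cite{Ch}.

\begin{theorem}\label{thm:max}
Let $s=1$ and $|a|\le M$. For a solution $P$, put $p=P/\vr$, $h=aw\sin\theta$ and
\[
\varphi=\vr^2Dp+ia\sin\theta\,p_\theta+a^2\sin^2\theta\,p_t,\qquad
\Gamma=\frac{\varphi_*-ih\varphi_\theta}{1-b}.
\]
Then
\begin{equation}\label{sos}
E[P]=\frac12\int\Big(|\varphi_t|^2+(1-b)|\Gamma|^2+w|\varphi_\theta|^2
+\frac{w|\varphi|^2}{\sin^2\theta}\Big)dr_*\,d\sigma ,
\end{equation}
and $E[P]>0$ unless $P=0$.
\end{theorem}

\begin{proof}
Define the operators
\[
Y=\vr^2D=w^{-1}(\p_*-\p_t),\qquad Z_\pm=-ia\sin\theta\,\p_\theta\pm a^2\sin^2\theta\,\p_t .
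\]
Then $\varphi=(Y-Z_-)p$, and $Y$ commutes with $Z_\pm$. Direct substitution gives
\begin{gather*}
\vr^3D^2\vr=Y^2+a^2,\qquad Z_+Z_-=a^2\sin^2\theta\,\Lambda-a^2,\\
T:=\vr^{-1}\T\vr=w(Y^2+a^2)+2\p_tY-\Lambda .
\end{gather*}
Therefore, for any field $p$,
\begin{equation}\label{key}
\frac{\Gamma-\varphi_t}{w}=\frac{(Y+Z_+)\varphi}{1-b}=(Y^2+a^2)p+\frac{a^2\sin^2\theta}{1-b}\,Tp .
\end{equation}
Using $\Gamma-\varphi_*=b\Gamma-ih\varphi_\theta$, we also find
\begin{align*}
w\Big[(Y-Z_-)\frac{\Gamma-\varphi_t}{w}-(Y^2+a^2)\varphi\Big]
&=a^2\sin^2\theta\,(\Gamma_*-\varphi_{tt})+ia\sin\theta\,\p_\theta(\Gamma-\varphi_*)-a^2w\varphi\\
&=a^2\sin^2\theta\,\mathcal P\varphi,
\end{align*}
where
\[
\mathcal P\varphi=-\varphi_{tt}+\Gamma_*
+\frac{\p_\theta\big(\sin\theta\,(w\varphi_\theta+ih\Gamma)\big)}{\sin\theta}
-\frac{w\varphi}{\sin^2\theta}.
\]
Applying $Y-Z_-$ to \eqref{key} now yields
\begin{equation}\label{RW}
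\mathcal P\varphi=\frac{w}{\sin^2\theta}(Y-Z_-)\Big(\frac{\sin^2\theta}{1-b}\,Tp\Big).
\end{equation}
This holds first for $a\ne0$, and then for $a=0$ by continuity.

Let $E'$ be the right side of \eqref{sos}. Integration by parts shows that
$dE'/dt=-\Re\int\mathcal P\varphi\,\bar\varphi_t\,dr_*d\sigma$, so $E'$ is conserved for solutions.
Now write $P=P_g$ and use \eqref{RW} with $p=u^+/\vr$. For the measure
$dt\,dr\,d\theta/(\vr^2\sin\theta)$, the adjoint of $Y-Z_-$ is $-(Y+Z_+)$, and the boundary terms
at the axis vanish. By \eqref{key},
\[
E'[P]=\Re\int Tp\cdot\p_t\overline{\Big((Y^2+a^2)p+\frac{a^2\sin^2\theta}{1-b}Tp\Big)}\,
\frac{dt\,dr\,d\sigma}{\vr^2}.
\]
The second summand integrates to zero in $t$. The first equals $\Re\langle g,\p_tD^2u^+\rangle$,
which is $E[P]$ by \eqref{work}. This proves \eqref{sos}.

If $E[P]=0$, then $\varphi\equiv0$, and \eqref{key} gives $D^2P=0$. Hence
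$P=A(v,\theta)+rB(v,\theta)$ with $v=t+r_*$. Both $A$ and $B$ have compact support in $v$, because
the data do. The equation becomes
\[
\Lambda_0P=\p_t\big(2\vr^2DP-2rP+a^2\sin^2\theta\,P_t-2ia\cos\theta\,P\big).
\]
Multiply by $v^k$ and integrate in $v$. Since $\Lambda_0$ is invertible, induction on $k$ shows
that all moments of $A$ and $B$ vanish. Thus $P=0$.
\end{proof}

\section{A Conserved Energy for Newman-Penrose-Weyl Scalars}

\noindent From now on $s=2$, and we scale the mass to $M=1$. Let
$\hat u(\omega)=\int e^{i\omega t}u\,dt$ and $\nu=a\omega$ for real $\omega$. The operator
$\Lambda$ becomes $\Lambda_0+\nu^2\sin^2\theta+4\nu\cos\theta$. It has simple eigenvalues
$\lambda_j$ and a real orthonormal basis of eigenfunctions $S_j$, all smooth in $\omega$. We write
$u_j=\int\hat u\,S_j\,d\sigma$. On these coefficients $D$ acts as $\p_r+i\omega\vr^2/\Delta$, and
$\T$ acts as an operator $\T_j$ equal to $\Delta^2\p_r\Delta^{-1}\p_r$ plus a potential. Put
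\[
(y,z)=\int yz\,\Delta^{-2}dr,\qquad W(z,y)=\Delta^{-1}(zy'-z'y).
\]
If $\T_jz=0$ and $\T_jy$ has compact support, Green's formula reads
\begin{equation}\label{green}
(\T_jy,z)=W(z,y)\big|_{r_+}^{\infty}.
\end{equation}

\subsection*{Teukolsky-Starobinsky Identities}
Let $(\mathcal Rq)(t)=\Delta^2\,\overline{q(-t)}$. The radial part of $\T$ is
$\Delta^2\p_r\Delta^{-1}\p_r$, so $\T\mathcal R=\mathcal R\T^*$. By Proposition \ref{prop:cons},
the antilinear operator $\C=\mathcal RD^4$ commutes with $\T$. On coefficients it acts by
$\C u=\Delta^2\overline{D^4u}$. If $y$ has compact support, then $\overline{(y,\C z)}=(\C y,z)$.

We use the following classical identities \cite{TP,Ch}; see also \cite{CT}. Let
\[
\fB_j=(\lambda_j^2+2\lambda_j+12\nu^2)^2-64\nu^2\lambda_j^2,\qquad \fC_j=\fB_j+144\omega^2,
\]
and let $\mathcal K=(1-x^2)(\p_x+\nu)^4(1-x^2)$ with $x=\cos\theta$. Then
\begin{equation}\label{TS}
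\C^2u=\fC_ju\quad\text{if }\T_ju=0,\qquad\qquad\mathcal K^*\mathcal KS_j=\fB_jS_j .
\end{equation}
In particular $\fB_j\ge0$. If $|\nu|\le\frac14$, then $\lambda_j\ge4-4|\nu|\ge3$, and factoring the
difference of squares gives $\fB_j\ge\lambda_j^4$. If $|\nu|\ge\frac14$, then
$|\omega|\ge\frac14$. Hence
\begin{equation}\label{gap}
\fC_j\ge\max(9,144\omega^2)\qquad\text{for all }|a|\le1 .
\end{equation}

The flux in \eqref{div} of the mode $e^{-i\omega t}u(r)S_j$, integrated over $\theta$, is
\[
G[u]=\Delta\Re\big(i\omega(D^2u)'\,\overline{D^2u}\big)-4\omega^2|Du|^2 .
\]
By \eqref{div}, $G[u]$ is constant wherever $\T_ju=0$. If $\T_ju$ has compact support, then
\begin{equation}\label{jump}
G[u]\big|_{r_+}^\infty=\Re\,i\omega(\T_ju,\C u).
\end{equation}

\begin{lemma}\label{lem:flux}
If $\T_ju=0$, then $G[u]=\frac{i\omega}2W(\C u,u)$. Consequently, for $A,B\in\mathbb C$,
\begin{equation}\label{diag}
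G[Au+B\,\C u]=(|A|^2-\fC_j|B|^2)\,G[u].
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi(r)$ be a smooth step from $0$ to $1$. Apply \eqref{jump} to $\chi u$ and to $(1-\chi)u$,
and subtract. With \eqref{green} this gives
\[
2G[u]=\Re\,i\omega(\T_j(\chi u),\C u)=\Re\,i\omega W(\C u,u).
\]
The Wronskian is purely imaginary, since
\[
\overline{W(\C u,u)}=\overline{(\T_j(\chi u),\C u)}=(\T_j\C(\chi u),u)=W(u,\C u).
\]
Formula \eqref{diag} follows from \eqref{TS} and the antisymmetry of $W$.
\end{proof}

For $\omega\ne0$, the equation $\T_ju=0$ has an outgoing solution $u_I\sim r^{-1}e^{i\omega r_*}$
as $r\to\infty$. Evaluating at infinity, we find $G[u_I]=-16\omega^6$ and
$\C u_I\sim16\omega^4r^3e^{-i\omega r_*}$. So the incoming solution satisfies
\begin{equation}\label{in}
u_{\rm in}=\frac{\C u_I}{16\omega^4}\sim r^3e^{-i\omega r_*},\qquad
G[u_{\rm in}]=\frac{\fC_j}{16\omega^2}.
\end{equation}

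If also $|a|<1$, the Frobenius method gives a solution $u_H=e^{-i\omega r_*}f(r)$ with $f$ smooth
and nonzero at $r_+$. Then $\C u_H=\Delta^2e^{i\omega r_*}\overline{f^{(4)}}$. This solution is
nonzero by \eqref{TS} and \eqref{gap}, and it vanishes at $r_+$. It is therefore independent of
$u_H$, and $G[u_H]\neq0$ by Lemma \ref{lem:flux}. Furthermore $D\C u_H=O(\Delta)$ and
$D^2\C u_H=e^{i\omega r_*}k(r)$ with $k$ smooth at $r_+$, so
\[
-\fC_jG[u_H]=G[\C u_H]=-\omega^2\vr^2|k|^2\big|_{r=r_+}\le0 .
\]
Thus $G[u_H]>0$. We rescale $u_H$ and $u_I$ so that
\begin{equation}\label{norm}
G[u_H]=1,\qquad G[u_I]=-1,\qquad |W(\C u_H,u_H)|=|W(\C u_I,u_I)|=2/|\omega| .
\end{equation}

\subsection*{Retarded and Advanced Solutions}
In this subsection and the next, $|a|<1$. We need the following case of
\cite[Theorem 1.1]{Mi}. Let $\mathfrak t$ be a time coordinate that equals, up to constants,
$t+r_*$ near the horizon and $t-r_*$ for large $r$. Let $\mathsf s=\pm2$, and let
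$u=\Delta^{\mathsf s}\psi_{\mathsf s}$ solve the Teukolsky equation. Suppose its data are smooth
and compactly supported on a spacelike hypersurface that crosses the future horizon and has
constant $t$ near infinity. Then, for $0<\alpha<1$ and $\epsilon>0$,
\begin{equation}\label{millet}
|u|\le C\,\mathfrak t^{-\alpha+\epsilon}\,
\frac{r^{\mathsf s+|\mathsf s|+\epsilon}}{(r+\mathfrak t)^{1+\mathsf s+|\mathsf s|}}
\qquad(\mathfrak t\ge1,\ r\ge r_+).
\end{equation}

The equation $\T u=0$ is the case $\mathsf s=2$, and $\T^*u=0$ is the complex conjugate of the case
$\mathsf s=-2$. Let $u$ be a retarded field for either operator, with compactly supported source.
At late times it agrees with a homogeneous solution supported in $|r_*|\le|t|+C$. That solution has
compactly supported data on every sufficiently early time translate of the hypersurface, and
$\mathfrak t$ is bounded below on the support of $u$. Taking $\alpha=\frac12$ and
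$\epsilon=\frac18$ in \eqref{millet}, we conclude that
\begin{equation}\label{L1}
\sup_{r>r_+,\ \theta}\ \int|u|\,dt<\infty .
\end{equation}
This is all that we take from \cite{Mi}. It applies to $u^+$, to $D^4u^+$ and to
$\mathcal R^{-1}u^-$.

For a compactly supported field $g$, define
\[
\N_j[g](\omega)=-\Re\,i\omega(g_j,\C u_j^+).
\]
Move all derivatives in \eqref{work} onto $g$. Then \eqref{L1} justifies Plancherel's theorem, and
\begin{equation}\label{planch}
E[P_g]=\frac1{2\pi}\int\sum_j\N_j[g]\,d\omega .
\end{equation}

\begin{lemma}\label{lem:CS}
For $\omega\ne0$ and compactly supported fields $f,g$, we have $\N_j[g]\ge0$ and
\begin{equation}\label{CS}
\big|((P_f)_j,g_j)\big|^2\le\frac{4}{\omega^2\fC_j}\,\N_j[f]\,\N_j[g].
\end{equation}
\end{lemma}

\begin{proof}
We have $\T_ju_j^+=g_j$, and both $u_j^+$ and $D^4u_j^+$ are bounded by \eqref{L1}. At infinity,
$u_I$ is bounded and $\C u_I$ is not. At $r_+$, $D^4u_H$ is bounded and
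$D^4\C u_H=\fC_j\Delta^{-2}\bar u_H$ is not. Hence $u_j^+=A_g^+u_H$ near $r_+$ and
$u_j^+=B_g^+u_I$ for large $r$. By \eqref{jump} and \eqref{norm},
\[
\N_j[g]=|A_g^+|^2+|B_g^+|^2\ge0 .
\]
The field $\C u^-$ is retarded, with source $\C g$, so it has the same form at the two ends.
Applying $\C$ once more shows that $u_j^-$ is a multiple of $\C u_H$ near $r_+$ and of $\C u_I$ for
large $r$. Therefore the homogeneous solution $(P_g)_j$ satisfies
\[
(P_g)_j=A_g^+u_H+A_g^-\,\C u_H=B_g^+u_I+B_g^-\,\C u_I
\]
for some $A_g^-$ and $B_g^-$. Evaluating $G$ on both expressions by \eqref{diag}, we get
\[
\N_j[g]=\fC_j\big(|A_g^-|^2+|B_g^-|^2\big).
\]
Finally, \eqref{green} with $y=u_j^+$ and $z=(P_f)_j$ gives
\[
((P_f)_j,g_j)=B_f^-B_g^+\,W(\C u_I,u_I)-A_f^-A_g^+\,W(\C u_H,u_H).
\]
Now \eqref{CS} follows from \eqref{norm} and the Cauchy-Schwarz inequality.
\end{proof}

\subsection*{Estimates Uniform in the Rotation Parameter}
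From here on, the constants in $\lesssim$ are universal. We measure derivatives with the Riemannian
metric $dt^2+dr_*^2+w^{-1}g_{S^2}$ and the standard connection on spin-weighted functions. The
spaces $H^k$ are defined with these derivatives and the measure $dt\,dr_*\,d\sigma$.

We have $w\le1$, $\p_*\log\Delta=\Delta'/\vr^2$ and $\p_*\log\vr=r\Delta/\vr^4$. The last two
functions, and all their $r_*$-derivatives, are bounded uniformly for $|a|\le1$. Hence the metric
and the line bundle have uniformly bounded geometry, and every weight $\Delta^k\vr^l$ varies by a
bounded factor on unit balls.

Let $\mathcal L$ be the conjugate of $w\T$ by such a weight. By \eqref{wT}, $\mathcal L$ is
uniformly hyperbolic and $\mathcal L+2\p_t^2$ is uniformly elliptic, and their coefficients are
bounded with all derivatives. The standard local estimates hold on unit balls and can be summed
over a uniformly locally finite cover. So finite-time energy estimates for $\mathcal L$ and its
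adjoint, and interior estimates for $\mathcal L+2\p_t^2$, hold with constants independent of $a$.

\begin{lemma}\label{lem:test}
Let $g=\Delta\vr^{-1}\gamma$, where $\gamma$ is a field with compact support in $|t|<3$. Then
\[
\int\sum_j(1+\omega^{-2})\,\N_j[g]\,d\omega\lesssim\|\gamma\|_{H^2}^2 .
\]
\end{lemma}

\begin{proof}
Write $u^+=\Delta^2\vr^{-5}\eta$. Then $\mathcal L\eta=\gamma$, where $\mathcal L$ corresponds to
this weight, so $\|\eta\|_{H^3(|t|<3)}\lesssim\|\gamma\|_{H^2}$. Since
$D=\vr^2\Delta^{-1}(\p_*-\p_t)$, we have
\[
|D^2g|\lesssim\vr^3\Delta^{-1}|\nabla^{\le2}\gamma|,\qquad
|\p_t^kD^2u^+|\lesssim\vr^{-1}|\nabla^{\le2+k}\eta|\quad(k=0,1).
\]
Let $Iu^+=\int_{-\infty}^tu^+dt'$. As $\vr^2\Delta^{-1}dr=dr_*$, it follows that
\begin{equation}\label{loc}
|\langle D^2g,\p_tD^2u^+\rangle|+|\langle D^2g,D^2Iu^+\rangle|\lesssim\|\gamma\|_{H^2}^2 .
\end{equation}
With \eqref{work} and \eqref{planch}, this bounds $\int\sum_j\N_j[g]\,d\omega$.

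For the weight $\omega^{-2}$, let $k_\delta(t)=-\frac12\operatorname{sgn}(t)e^{-\delta|t|}$, so
that $\hat k_\delta=-i\omega/(\omega^2+\delta^2)$. Then
\[
\frac1{2\pi}\int\sum_j\frac{\N_j[g]}{\omega^2+\delta^2}\,d\omega
=-\Re\langle D^4g,k_\delta*u^+\rangle .
\]
Put $U=\int u^+dt$ and $g_0=\int g\,dt$. As $\delta\to0$, we have $k_\delta*u^+\to\frac12U-Iu^+$
boundedly, by \eqref{L1}. The left side converges monotonically, so
\begin{equation}\label{low}
\frac1{2\pi}\int\sum_j\frac{\N_j[g]}{\omega^2}\,d\omega
=\Re\langle D^2g,D^2Iu^+\rangle-\frac12\Re\int\p_r^2g_0\,\p_r^2\bar U\,dr\,d\sigma .
\end{equation}
The first term is covered by \eqref{loc}.

For the second term, expand $U$ and $g_0$ in eigenfunctions of $\Lambda_0$, with coefficients
$U_\ell$ and $g_\ell$. By \eqref{Q}, the function $V=U_\ell''$ solves
\[
(\Delta V')'-\ell(\ell+1)V=g_\ell'' .
\]
Both $U_\ell$ and $V''$ are bounded, by \eqref{L1}. Thus $V$ is $C^1$ up to $r_+$. At infinity, the
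static equation for $U_\ell$ has the exponents $\ell+2$ and $1-\ell$, so $V=O(r^{-1-\ell})$ and
$V'=O(r^{-2-\ell})$. We may therefore integrate by parts:
\[
-\Re\int g_\ell''\bar V\,dr=\int\big(\Delta|V'|^2+\ell(\ell+1)|V|^2\big)dr
=\Re\int g_\ell'\bar V'\,dr .
\]
By the Cauchy-Schwarz inequality, this quantity is at most $\int|g_\ell'|^2\Delta^{-1}dr$. Since
$|\p_rg_0|\lesssim\vr\int(|\gamma|+|\gamma_*|)\,dt$, its sum over $\ell$ is
$\lesssim\|\gamma\|_{H^1}^2$.
\end{proof}

We can now prove the main result. In its statement the mass is restored.

\begin{theorem}\label{thm:weyl}
There are universal constants $c_0,C>0$ such that the following statements hold for all
$|a|\le M$. Let $P$ be a solution with $s=2$, and let $p=P/\vr^3$.
\begin{enumerate}
\item The local conserved energy $E$ of Proposition \ref{prop:cons} is positive-definite. At every
time,
\begin{equation}\label{coer}
E[P]\ge c_0M^2\int|p|^2\,dr_*\,d\sigma .
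\end{equation}
\item On the whole exterior,
\[
M^3|p|^2\le C\Big(\sum_{k=0}^3E[(M\p_t)^kP]+\sum_{k=0}^1E[(M\p_t)^k\Lambda P]\Big).
\]
In particular, $r^{-3}\Delta^2\Psi_0$ and $r\Psi_4$ are bounded for all time.
\item If $a\neq0$, the norm in \eqref{coer} cannot be replaced by that of
$H^\epsilon(dr_*;L^2(d\sigma))$ for any $\epsilon>0$ and any positive constant. Moreover, $c_0$
cannot exceed $9$.
\end{enumerate}
\end{theorem}

\begin{proof}
By scaling we may take $M=1$. Let $\mathcal L=\vr^{-3}w\T\vr^3$, so that $\mathcal Lp=0$.

(1) Suppose first that $|a|<1$, and write $P=P_f$. By \eqref{planch} and Lemma \ref{lem:CS},
$E[P]\ge0$. For $g$ and $\gamma$ as in Lemma \ref{lem:test}, Plancherel's theorem gives
\[
\int p(t)\gamma(-t)\,dt\,dr_*\,d\sigma=\frac1{2\pi}\int\sum_j(P_j,g_j)\,d\omega .
\]
Replacing $p$ by $p_{tt}$ multiplies the integrand on the right by $-\omega^2$. By \eqref{CS} and
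\eqref{gap},
\[
|(P_j,g_j)|\le\frac{2}{3|\omega|}\sqrt{\N_j[f]\N_j[g]},\qquad
\omega^2|(P_j,g_j)|\le\frac16\sqrt{\N_j[f]\N_j[g]} .
\]
Sum over $j$, integrate in $\omega$, and use \eqref{planch} and Lemma \ref{lem:test}. Axially
symmetric test functions suffice, by averaging over rotations, so
\[
\|p\|_{H^{-2}(|t|<3)}+\|p_{tt}\|_{H^{-2}(|t|<3)}\lesssim E[P]^{1/2}.
\]
Since $(\mathcal L+2\p_t^2)p=2p_{tt}$, the interior elliptic estimate yields
$\|p\|_{L^2(|t|<2)}\lesssim E[P]^{1/2}$.

To pass to a time slice, let $\mathcal L^*$ be the adjoint for $dt\,dr_*\,d\sigma$. Solve
$\mathcal L^*\eta=0$ with $\eta=0$ and $\eta_t=p$ at $t=0$. Let $\chi(t)$ equal $1$ near $0$ and
vanish for $|t|\ge1$. Integrating $\mathcal Lp\cdot\chi\bar\eta=0$ over $t>0$ and using the energy
estimate for $\eta$, we get
\[
\int_{t=0}(1-b)|p|^2=\int_{t>0}p\,\overline{[\mathcal L^*,\chi]\eta}
\lesssim\|p\|_{L^2(|t|<1)}\,\|p(0)\|_{L^2}.
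\]
This proves \eqref{coer} at $t=0$, and by time translation at every time.

Now let $|a|=1$, and fix the Cauchy data of $P$ at any given time as functions of $(r,\theta)$.
They are supported in a compact subset of $r>1$. Hence they are also admissible data for all
$|a'|<1$ close to $a$. After higher time derivatives are eliminated by the equation, both sides of
\eqref{coer} are integrals of the data and their derivatives, with coefficients that are continuous
in $a'$. Letting $a'\to a$ proves \eqref{coer} for $|a|=1$. In all cases, $E[P]=0$ forces $P=0$ at
every time.

(2) Part (1), applied to $P$ and $P_t$, bounds $p$ and $p_t$ in $L^2$ on each slice. Multiplying
$\mathcal Lp=0$ by $\chi^2\bar p$ and integrating bounds $\nabla p$ in $L^2$ on a slab. The
finite-time energy estimate then gives
\[
\|p(t)\|_{L^2}^2+\|p_*(t)\|_{L^2}^2\lesssim E[P]+E[P_t]\qquad\text{for all }t .
\]
Apply this to the solutions $P_t$, $P_{tt}$ and $\Lambda P$. It follows that
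\[
\Lambda_0p=\Lambda p+a^2\sin^2\theta\,p_{tt}-4ia\cos\theta\,p_t
\]
is bounded in $H^1(dr_*;L^2(d\sigma))$ by the stated energies. The Sobolev inequalities on the line
and on the sphere complete the proof.

(3) Take $\nu=a\omega$ large and positive. Let $\chi(x)$ be smooth, equal to $1$ for $x\le0$ and to
$0$ for $x\ge\frac12$, and put $S=\chi e^{-\nu x}(1+x)/(1-x)$. Then
\[
\mathcal KS=(1-x^2)e^{-\nu x}\p_x^4\big(\chi(1+x)^2\big)
\]
is supported in $x\ge0$ and is bounded independently of $\nu$, whereas $\|S\|^2\gtrsim e^{\nu}$. By
\eqref{TS}, some $j$ has $\fB_j\lesssim e^{-\nu}$; this degeneracy is known, see \cite{CT}. Hence
there are pairs $(\omega_0,j)$ with $|\omega_0|\to\infty$ and $\fC_j/(16\omega_0^2)\to9$.

For such a pair, choose a smooth $k(\omega)$ supported close to $\omega_0$ with $\int|k|^2=2\pi$,
and put
\[
\tilde P=\frac1{2\pi}\int e^{-i\omega t}k\,u_{\rm in}S_j\,d\omega,\qquad
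B(v,\theta)=\frac1{2\pi}\int e^{-i\omega v}k\,S_j\,d\omega .
\]
The asymptotic expansion of $u_{\rm in}$ may be differentiated in $r$ and $\omega$. So, for large
$r$ and every $N$,
\[
\vr^{-3}\tilde P=B(t+r_*,\theta)+O\big(r^{-1}(1+|t+r_*|)^{-N}\big),
\]
together with derivatives. Let $P$ be the solution whose data at $t=-\tau$ are those of $\tilde P$,
cut off smoothly at the ends of the interval $\tau/2\le r_*\le2\tau$.

Integrate \eqref{div} for $\tilde P$ over the rectangle $-\tau\le t\le0$, $\tau/2\le r_*\le2\tau$.
The cutoff errors, and the contributions of the sides $t=0$ and $r_*=2\tau$, decay faster than any
power of $\tau$. Up to errors of the same kind, the side $r_*=\tau/2$ carries the total flux. By
Plancherel's theorem and \eqref{in}, as $\tau\to\infty$,
\[
E[P]\to\frac1{2\pi}\int|k|^2\frac{\fC_j}{16\omega^2}\,d\omega .
\]
This limit can be made arbitrarily close to $9$. Meanwhile $\|p(-\tau)\|_{L^2}\to\|B\|_{L^2}=1$ and
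$\|p(-\tau)\|_{H^\epsilon}\to\|B\|_{H^\epsilon}\ge(|\omega_0|/2)^\epsilon$. Both assertions follow.
\end{proof}

The density \eqref{e} contains three derivatives of $P$, while \eqref{coer} contains none. Part (3)
shows that this loss is a property of the energy itself. It comes from incoming waves that
concentrate on the axis, whose energy is due almost entirely to the term $144M^2\omega^2$ of the
radial Teukolsky-Starobinsky constant. We do not know whether $E$ has a pointwise positive density
for $s=2$ and $a\ne0$, as it does for $s=1$ by \eqref{sos}.

\end{document}
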